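\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Cl}{\mathbb{C}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
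\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cross}{Cr}

\title{Crossing symmetry for arbitrarily many particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive a crossing property for scattering processes with any numbers of incoming and outgoing particles from the axioms of massive local quantum field theory, in three or more spacetime dimensions. Such results were known for four and five particles. When the momenta of a fast incoming and a fast outgoing particle are continued to their negatives on the complex mass shell, the amplitude turns into the crossed matrix element conjectured by Caron-Huot, Giroux, Hannesdottir and Mizera. For all particle numbers, this holds on a non-empty open set of configurations of the remaining particles. For processes with two incoming particles it holds for every state of the remaining outgoing ones, and it implies that production amplitudes in crossed channels are analytic continuations of each other.
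\end{abstract}

\maketitle

\section{Introduction}

Crossing symmetry says that a particle entering a collision and its antiparticle leaving it are described by one analytic function of the momenta. It is an input of the S-matrix bootstrap and of the construction of integrable models. In the operator-algebraic form of this construction, it is one of the two conditions that make the vacuum separating for a twisted Araki--Woods algebra \cite{CL}. Correa da Silva, Giorgetti and Lechner \cite{CGL} have isolated its structure in the equation $\Cross_S(T)=T^*$, where the crossing map $\Cross_S$ rotates the four tensor legs of an operator $T$ by means of a Tomita operator~$S$. In these works, crossing symmetry is a condition on a given operator. Here we ask whether the scattering operator of a local theory has to satisfy it.

For four particles, Bros, Epstein and Glaser gave an affirmative answer in 1965 \cite{BEG65}. The case of five particles was settled by Bros \cite{Bros}, who also proposed an approach to the general case. For six or more particles, the only proofs known to us are perturbative: Mizera treated planar Feynman diagrams \cite{Mizera}, and Caron-Huot, Giroux, Hannesdottir and Mizera conjectured general crossing relations and verified them at tree level \cite{CGHM}. For the role of multi-particle crossing in the inverse scattering problem, see \cite{Schroer}.

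The relation conjectured in \cite{CGHM} for the crossing of two particles is the following. Single out an incoming particle $a$ and an outgoing particle $b$, and count both momenta $k_a,k_b$ as incoming. The other particles, called \emph{spectators}, form an incoming state $\Phi$ and an outgoing state $\Psi$. Boost $a$ and $b$ by a large factor $u$, and rotate $u$ through the upper half plane to the negative axis, so that $k_a$ and $k_b$ change sign. The amplitude should then continue as
\begin{equation}\label{eq:crossing}
 \langle a^*_\out(-k_b)\Psi,\,a^*_\inn(k_a)\Phi\rangle
 \quad\rightsquigarrow\quad
 -\langle a^*_\inn(-k_a)\Psi,\,a^*_\out(k_b)\Phi\rangle ,
\end{equation}
where the operators on the right create the antiparticles. If the left side is read as a matrix element $\langle\Psi\otimes g,T(f\otimes\Phi)\rangle$, then the scalar product on the right has the form $\langle f'\otimes\Psi,T^*(\Phi\otimes g')\rangle$. This is the index pattern of $\Cross_S(T)=T^*$, with two of the four legs carrying many particles.

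The purpose of this article is to prove \eqref{eq:crossing} for any number of spectators. The difficulty is that locality gives analyticity only in tubes which miss the complex mass shell. Moreover, at a general physical point a multi-particle amplitude is only known to be a finite sum of boundary values of analytic functions \cite{BEG72}, so that one first has to find a function to continue.

\medskip

In Section~\ref{sec:retarded}, we express both sides of \eqref{eq:crossing} through one retarded product (Prop.~\ref{prop:reduction}). This material is essentially classical \cite{Araki61,EGM,EGS}.

Section~\ref{sec:discs} contains the analytic argument. Causality and the spectrum condition enlarge the tube near physical points \cite{BEG72,EGS}. We observe that by scaling, the enlargement at energy $u$ has size at least of order $1/u$ (Lemma~\ref{lemma:local}). Since $\int du/u$ diverges, these small gains can be added up along an explicit analytic disc until the mass shell is reached (Prop.~\ref{prop:disc}). The argument does not depend on the number of variables.

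In Section~\ref{sec:main}, we prove \eqref{eq:crossing} for all spectator configurations that satisfy a geometric condition (Thm.~\ref{thm:main}). We then show that for every process with at least two incoming and two outgoing particles, this condition holds on a non-empty open set (Prop.~\ref{prop:admissible}). The path lies on the complex mass shell, and along it the spectator momenta change by $O(1/u)$.

Section~\ref{sec:production} treats two incoming particles. Here no geometric condition is needed, and $\Psi$ may be an arbitrary vector (Thm.~\ref{thm:production}). Crossing twice, we find that the amplitudes for $a+c\to\bar b+X$ and $a+b\to\bar c+X$ are analytic continuations of each other, for every final state $X$ (Cor.~\ref{cor:channels}).

As in \cite{BEG65}, the continuation takes place at high energies. We do not prove the relations of \cite{CGHM} in which whole clusters are crossed, and our paths do not change the number of incoming particles.

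\begin{remark}\label{remark:setting}
We collect our assumptions and conventions. We consider a local net of von Neumann algebras on Minkowski space $\Rl^d$, $d\geq3$, acting on a Hilbert space $\Hil$ and covariant under translations $e^{iP\cdot x}$ with a unique invariant vector $\Om$. The spectrum $\Sigma$ of $P$ consists of $0$, finitely many mass shells $H_m$ with $0<m<M$, and a subset of $\{k^2\geq M^2,\,k^0>0\}$. The theory is asymptotically complete; this is used only to identify boundary values with the two sides of \eqref{eq:crossing}. Lorentz covariance is not needed.

We write $k=(k^+,k^-,k_\perp)$ with $k^\pm=k^0\pm k^1$, so that
\[
 k\cdot x=\tfrac12(k^+x^-+k^-x^+)-k_\perp\cdot x_\perp .
\]
The open forward cone is $V_+$, and $x\leq y$ means $y-x\in\overline{V_+}$. Norms $|\cdot|$ and open balls $\Ball_s(p)$, $\Ball_s=\Ball_s(0)$, are Euclidean. The Fourier transform is $\tilde f(k)=\int e^{-ik\cdot x}f(x)\,dx$.

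A \emph{local tube} at a real point $p$ is a set $\Ball_s(p)+i(\Gamma\cap\Ball_s)$, where $\Gamma$ is an open convex cone. A holomorphic function on it that is bounded by $C|\Im k|^{-q}$ has a distributional boundary value. This boundary value depends continuously on the function for fixed $C,q$, and its wave front set lies in the dual cone of $\Gamma$. If $\Gamma$ contains a tangent vector of a real analytic submanifold through $p$, then the boundary value can be restricted to the submanifold near $p$, and restriction commutes with taking boundary values. See \cite[Sects.~3.1, 8.1, 8.2, 8.5]{Hormander}.
\end{remark}

\section{Retarded products and scattering amplitudes}\label{sec:retarded}

Let $N=\{a,b\}\cup N_0$, where $N_0=\{1,\dots,n\}$ labels the spectators. A \emph{channel} is a non-empty proper subset $I\subset N$, and we write $k_I=\sum_{i\in I}k_i$. The spaces
\[
 \CP=\{k\in(\Rl^d)^N:k_N=0\},\qquad \CX=(\Rl^d)^N/\Rl^d
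\]
are dual to each other through $k\cdot x=\sum_ik_i\cdot x_i$. We fix particle masses $m_i$, and denote the mass shell $\{k\in\CP:k_i^2=m_i^2\text{ for all }i\}$ by $\CM$ and its complexification by $\CM_\Cl$.

Put $K_i=-(\Box_{x_i}+m_i^2)$ and $K=\prod_iK_i$. We fix local operators $B_i$ whose translates $B_i(x_i)$ are smooth in norm, such that $K_iB_i(x_i)\Om$ and $K_iB_i(x_i)^*\Om$ have spectral support in $\{k^2\geq M^2\}$. Applying a polynomial in $\Box$ brings any smooth local operator into this form without changing the vectors of mass $m_i$ that it creates.

For a test function $h$ supported near a point of $\pm H_{m_i}$, let
\begin{gather*}
 B_i(h)=\int dx\,B_i(x)\int dk\,h(k)e^{-ik\cdot x},\\
 h^t=e^{it\epsilon_i}h,\qquad
 \epsilon_i(k)=k^0\mp(\boldsymbol k^2+m_i^2)^{1/2}.
\end{gather*}
By Haag--Ruelle theory \cite{Araki99} and the energy bounds of \cite{Buchholz}, the operators $B_i(h^t)$ converge strongly on vectors of bounded energy as $t\to-\infty$ and as $t\to+\infty$, cf.\ \cite[Sect.~3]{BBS}. We call the limits $B_i^\inn(h)$ and $B_i^\out(h)$. On the upper shell they are the asymptotic creation operators of $B_i(h)\Om$, and on the lower shell the annihilation operators of $B_i(h)^*\Om$.

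\begin{definition}\label{def:amplitude}
Let $k\in\CM$, and let the $h_i$ be supported near $k_i$. Put
\[
 \Phi=\prod_{j\in N_0,\;k_j^0>0}B_j^\inn(h_j)\,\Om,\qquad
 \Psi=\prod_{j\in N_0,\;k_j^0<0}B_j^\out(h_j)^*\,\Om .
\]
The \emph{amplitude} near $k$ is the multilinear functional
\[
 \CT(h)=\langle\Psi,[B_b^\out(h_b),B_a^\inn(h_a)]\Phi\rangle .
\]
We identify a distribution on $\CM$ with such a functional by integrating it against $\delta(k_N)\prod_i\delta(k_i^2-m_i^2)h_i(k_i)$.
\end{definition}

If $|k_a^0|$ and $|k_b^0|$ exceed the energy of $\Phi$, one term of the commutator vanishes:
\begin{equation}\label{eq:twosides}
 \CT(h)=
 \begin{cases}
 \phantom{-}\langle B_b^\out(h_b)^*\Psi,\,B_a^\inn(h_a)\Phi\rangle, & k_a^0>0>k_b^0,\\[1mm]
 -\langle B_a^\inn(h_a)^*\Psi,\,B_b^\out(h_b)\Phi\rangle, & k_a^0<0<k_b^0 .
 \end{cases}
\end{equation}
These are the two sides of \eqref{eq:crossing}.

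For $J\subset N$, arrange the $B_i(x_i)$, $i\in J$, so that $x_i^0+s_i$ increases from right to left. Let $\sT_J$ be this product, averaged over independent $s_i$ with a smooth compactly supported density. It is bounded together with all its derivatives.

A channel $I$ is a \emph{past set} of $x\in\CX$ if $x_j\leq x_i$ and $i\in I$ imply $j\in I$. These $x$ form an open cone $U_I$. Let $U_I^\ell$ consist of the points at distance more than $\ell$ from $\CX\setminus U_I$. By locality, we can fix $\ell$ so that
\begin{equation}\label{eq:factor}
 \sT_J=\sT_{J\setminus I}\,\sT_{J\cap I}\quad\text{on }U_I^\ell,\qquad J\subset N .
\end{equation}

The \emph{cuts} of an ordered partition $(I_1,\dots,I_s)$ of $N$ are the channels $I_1\cup\dots\cup I_l$, $l<s$. For $w=\langle\Om,\sT_{I_s}\cdots\sT_{I_1}\Om\rangle$ and every cut $I$, translation covariance and the choice of the $B_i$ give
\begin{equation}\label{eq:spectral}
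 \begin{aligned}
 &k_I\in\Sigma &&\text{on the support of }\tilde w,\\
 &k_I^2\geq M^2 &&\text{on the support of }\widetilde{Kw},\text{ if $|I|=1$ or $|I^c|=1$}.
 \end{aligned}
\end{equation}

Let $\xi\in\Rl^N$ satisfy $\xi_N=0$ and $\xi_I\neq0$ for all channels. The associated \emph{generalized retarded product} is
\begin{equation}\label{eq:R}
 R_\xi=\sum(-1)^{s-1}\sT_{I_s}\cdots\sT_{I_1},\qquad r_\xi=K\langle\Om,R_\xi\Om\rangle,
\end{equation}
where the sum runs over the ordered partitions all of whose cuts have $\xi_I<0$.

\begin{lemma}\label{lemma:support}
\leavevmode
\begin{enumerate}[a)]
\item If $\xi_I<0$, then $R_\xi$ vanishes on $U_I^\ell$.
\item Let $\Gamma_\xi\subset\CP$ be the convex cone generated by the vectors $(\xi_i'w)_{i\in N}$, where $w\in\overline{V_+}$, $\xi'_N=0$, and $\xi'_I\xi_I\geq0$ for all $I$. For $\delta\in\Gamma_\xi$, the function $\delta\cdot x$ is bounded above on the support of $R_\xi$. There is an interior point $\gamma$ of $\Gamma_\xi$ with $\gamma\cdot x\leq C-|x|$ on this support.
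\end{enumerate}
\end{lemma}

\begin{proof}
a) By \eqref{eq:factor}, $R_\xi$ is a combination of products $\sT_{G_t}\cdots\sT_{G_1}$ in which each block lies in $I$ or in $I^c$. Call $l<t$ an exit if $G_l\subset I$ and $G_{l+1}\subset I^c$. The product arises exactly from the partitions obtained by merging $G_l$ and $G_{l+1}$ at some of the exits. With $S_l=\xi_{G_1\cup\dots\cup G_l}$, its coefficient is therefore
\[
 \prod_{l\text{ an exit}}(1-1_{S_l<0})\prod_{l<t\text{ not an exit}}(-1_{S_l<0}).
\]
Suppose this is non-zero. Then every maximal run of blocks in $I$ starts at a partial sum $\leq0$ and ends at a partial sum $\geq0$, and these are not both zero. Adding up the runs gives $\xi_I>0$.

b) With $I(t)=\{i:w\cdot x_i<t\}$, we have
\begin{equation}\label{eq:layer}
 \sum_i\xi_i'\,w\cdot x_i=-\int\xi'_{I(t)}\,dt .
\end{equation}
If $t$ lies in a sufficiently long gap between the numbers $w\cdot x_i$, then $x\in U^\ell_{I(t)}$, and a) gives $\xi'_{I(t)}\geq0$. The other gaps contribute a bounded amount. Finally, $\Gamma_\xi$ spans $\CP$ and so has interior points. Applying the bound to the vertices of a simplex around such a point and rescaling gives $\gamma$.
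\end{proof}

\begin{proposition}\label{prop:reduction}
Let $k\in\CM$ be a point at which the differentials $d(k_i^2)$ are independent and $k_i+k_j\neq0$ for $i\neq j$. Suppose that $\xi_I>0$ whenever $a\in I$, $b\notin I$, and also whenever $k_I\in\Sigma$ and one of $I,I^c$ lies in $N_0$. If the wave front set of $\tilde r_\xi$ at $k$ contains no conormal of $\CM$, then
\[
 \tilde r_\xi|_\CM=c\,\sgn(k_a^0k_b^0)\,\CT\quad\text{near }k,
\]
where $c\neq0$ depends only on the numbers of incoming and outgoing spectators.
\end{proposition}

\begin{proof}
We smear $\langle\Om,R_\xi\Om\rangle$ with the functions $h_i^{t_i}-h_i^{-t_i}$, let $t_1,\dots,t_n,t_a,t_b$ tend to infinity in this order, and compute the limit in two ways.

By the assumption on the wave front set, integrating $\tilde r_\xi$ against a test function near $k$ over all variables other than the $\epsilon_i(k_i)$ gives a smooth function of these variables. As
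\[
 \frac{h_i^{t}-h_i^{-t}}{k_i^2-m_i^2}\longrightarrow2\pi i\,\sgn(k_i^0)\,\delta(k_i^2-m_i^2)\,h_i ,
\]
the limit is a fixed multiple of $\prod_i\sgn(k_i^0)\cdot\tilde r_\xi|_\CM$.

For the second computation, \eqref{eq:spectral} and the assumption on $\xi$ let us keep only those terms of \eqref{eq:R} in which $b\in I_1$ and $a\in I_s$. All such partitions occur. Denote their sum by $R'_N$, and define $R'_J$ likewise for $J\supset\{a,b\}$.

If the time $x_j^0$ of a spectator is much earlier than all other times, then $\sT_I=\sT_{I\setminus j}B_j(x_j)$ for $I\ni j$. The terms in which $\{j\}$ is a block then cancel those in which $j$ belongs to a larger block other than $I_1$. Hence $R'_J=R'_{J\setminus j}B_j(x_j)$. In the same way, $R'_J=B_j(x_j)R'_{J\setminus j}$ if $x_j^0$ is much later than all other times.

The function with which $B_j$ is smeared in $B_j(h_j^t)$ has polynomially bounded $L^1$-norm, and it is supported in $|x^0-t|\leq|t|/2$ up to a rapidly decreasing error. So the limit $t_j\to\infty$ replaces $R'_J$ by $B_j^\out R'_{J\setminus j}-R'_{J\setminus j}B_j^\inn$. Because $k_i+k_j\neq0$, only the second term contributes if $j$ is incoming, and only the first if $j$ is outgoing. After $n$ steps we have $\pm\langle\Psi,R'_{\{a,b\}}\Phi\rangle$.

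Now $R'_{\{a,b\}}$ equals $[B_b(x_b),B_a(x_a)]$ for early $x_a^0$ and vanishes for late $x_a^0$. The last two limits therefore replace it by $-[B_b^\out-B_b^\inn,B_a^\inn]$. Since $k_a+k_b\neq0$, we have $[B_b^\inn,B_a^\inn]=0$, and the claim follows.
\end{proof}

\section{Analytic continuation along a lightlike direction}\label{sec:discs}

We construct analytic continuations as limits of entire functions, in the manner of \cite{BT}. This makes them single-valued and lets us use the maximum principle.

\begin{definition}
A bounded function $f$ on $\CX$ is \emph{summable} on an open set $\CW\subset\CP_\Cl$ if the entire functions
\[
 F_\nu(k)=\int_\CX e^{-ik\cdot x-|x|^2/\nu}f(x)\,dx,\qquad\nu\geq1,
\]
converge locally uniformly on $\CW$ as $\nu\to\infty$, and on each bounded subset of $\CW$ obey a bound $|F_\nu(k)|\leq C|\Im k|^{-q}$ that is uniform in $\nu$.
\end{definition}

Since $F_\nu\to\tilde f$ as distributions on $\CP$, the limit function has boundary value $\tilde f$ from every local tube contained in $\CW$.

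The qualitative content of the next lemma is the local analyticity theorem of \cite{BEG72,EGS}. What matters for us is that the size of the local tube is proportional to $s$.

\begin{lemma}\label{lemma:local}
Let $\CF$ be a set of channels. Let $\Gamma\subset\CP$ be an open convex cone such that $\delta\cdot x<0$ for all non-zero $\delta\in\overline\Gamma$ and all non-zero $x\in\CX\setminus\bigcup_{I\in\CF}U_I$. Then there is $\kappa>0$ with the following property.

Let $f$ be bounded, $p\in\CP$ and $0<s\leq1$. Suppose that for each $I\in\CF$ there is a bounded function $f_I$ which vanishes on $U_I^\ell$ and satisfies $\tilde f_I=\tilde f$ on $\Ball_s(p)$. Then $f$ is summable on $\Ball_{\kappa s}(p)+i(\Gamma\cap\Ball_{\kappa s})$, with an exponent $q$ independent of $f,p,s$.
\end{lemma}

\begin{proof}
Replacing $f(x)$ by $e^{-ip\cdot x/s}f(x/s)$, and likewise $f_I$, we may assume $p=0$ and $s=1$. The families $(f,(f_I))$ satisfying the assumption then form a Banach space $\mathcal B$ under the supremum norm.

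The analytic wave front set of a Fourier transform contains only directions opposite to the asymptotic directions of the support \cite[Lemma~8.4.17]{Hormander}. Applying this to each $f_I$, we see that over $\Ball_1$ the analytic wave front set of $\tilde f$ contains only directions $-x$ with $x\notin\bigcup_{I\in\CF}U_I$. By \cite[Thm.~8.4.15]{Hormander}, there is an integer $q$ such that $\tilde f|_{\Ball_{1/2}}$ is the boundary value of a holomorphic function $F$ with
\[
 |F(k)|\leq q\,|\Im k|^{-q}\quad\text{on}\quad\Ball_{1/2}+i(\Gamma\cap\Ball_{1/q}).
\]
The elements of $\mathcal B$ for which a given $q$ works form a convex symmetric set, which is closed by Montel's theorem. By Baire's theorem, one of these sets contains a ball about $0$. So one $q$ works for all $f$, if we allow a constant factor in the bound.

Let $\kappa=\min(1/q,1/10)$ and $k=v+i\delta$ with $|v|<\kappa$, $\delta\in\Gamma\cap\Ball_\kappa$. We have $F_\nu=\tilde f*g_\nu$, where $g_\nu$ is the normalized Gaussian proportional to $e^{-\nu|k|^2/4}$, extended holomorphically. Choose $\psi\in C_c^\infty(\Ball_{1/2})$ equal to $1$ on $\Ball_{1/3}$, and let $\psi_\delta(v')$ be the Taylor polynomial of order $q$ of $\psi$ at $v'$, evaluated at $v'+i\delta$. Shifting the integration in $(\psi\tilde f)*g_\nu$ by $i\delta$, as in the proof of \cite[Thm.~3.1.15]{Hormander}, gives
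\[
 F_\nu(k)=\int\psi_\delta(v')\,F(v'+i\delta)\,g_\nu(v-v')\,dv'+O(e^{-c\nu})
\]
uniformly in $k$. Indeed, the Stokes term and the contribution of $(1-\psi)\tilde f$ involve $g_\nu$ only at points whose real part has norm at least $1/5$ and whose imaginary part has norm at most $1/10$. The integral is bounded by $C|\delta|^{-q}$ and tends to $F(k)$.
\end{proof}

\begin{proposition}\label{prop:disc}
Let $f$ be bounded, and let $e,\gamma\in\CP\setminus\{0\}$ satisfy $e\cdot x\leq C$ and $\gamma\cdot x\leq C-|x|$ on its support. Let $p\in\CP$ and $z=z_++z_-\in\CP$ with $z_+\neq0$. For each sign with $z_\pm\neq0$, assume that there are $\kappa,u_0>0$ and an open convex cone $\Gamma_\pm\not\ni0$ containing $\gamma$ and $-z_\pm$, such that $f$ is summable on
\begin{equation}\label{eq:tubes}
 \Ball_{\kappa/|u|}\Big(p+ue+\frac{gz}u\Big)+i\big(\Gamma_\pm\cap\Ball_{\kappa/|u|}\big)
 \qquad\text{for }\pm u\geq u_0,\quad 0\leq g\leq1 .
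\end{equation}
Then there are $\eta,R>0$, not depending on $f$, such that $f$ is summable on the connected open set
\[
 \CW=\Big\{p'+ue+\frac{z'}u:\ p'\in\Ball_\eta(p),\ z'\in\Ball_\eta(z),\ |u|>R,\ \Im u>0\Big\}.
\]
\end{proposition}

\begin{proof}
Fix $\chi\in C_c^\infty(1,2)$ with $\chi\geq0$ and $\int\chi=1$. For large $\Lambda$, consider the following probability measure on $[e^\Lambda,e^{2\Lambda}]$ and its Cauchy transforms:
\[
 \sigma(dv)=\chi\Big(\frac{\log v}\Lambda\Big)\frac{dv}{\Lambda v},\qquad
 G_\pm(u)=\int\frac{\sigma(dv)}{u\mp v},\quad\Im u>0 .
\]
The $G_\pm$ are bounded and continuous on the closed half plane. On the real axis they are real outside the interval $D_\pm=\pm[e^\Lambda,e^{2\Lambda}]$, and for real $u\neq0$
\begin{equation}\label{eq:G}
 0\leq-\Im G_\pm(u)\leq\frac{\pi\|\chi\|_\infty}{\Lambda|u|},\qquad
 u\Re G_\pm(u)=\sigma([0,|u|])+O(\Lambda^{-2}).
\end{equation}
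To see the second relation, substitute $v=|u|e^s$. The error is the principal value integral of $\Lambda^{-1}\chi((\log|u|+s)/\Lambda)$ against one of the functions $(1\pm e^s)^{-1}-1_{s<0}$. These are odd, and integrable after multiplication by $s$.

We consider the analytic discs
\[
 \phi(u)=p''+ue+z''G_+(u)+z_-G_-(u)+i\eps\gamma,\qquad\Im u\geq0,
\]
with real parameters subject to $|p''-p|\leq\eta'$, $|z''-z_+|\leq\eta'$ and $0<\eps\leq\eta'$. We first take $\Lambda$ large and then $\eta'$ small.

Let $u\in D_\pm$ and $z_\pm\neq0$. By \eqref{eq:G}, $\phi(u)$ lies in the set \eqref{eq:tubes} with $g=\sigma([0,|u|])$, even with $\kappa/2$ in place of $\kappa$. Finitely many of the sets \eqref{eq:tubes} therefore cover all these points. Moreover $|\Im\phi(u)|\geq c\eps$, because $\Im\phi(u)$ is a non-negative combination of vectors in a compact convex subset of $\Gamma_\pm$.

For all other real $u$ we have $\Im\phi(u)=\eps\gamma$. At these points the $F_\nu$ converge uniformly and are bounded by $C\eps^{-\dim\CX}$, by the assumption on $\gamma$.

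Hence $F_\nu\circ\phi$ converges uniformly on the real axis, and is bounded there by $C'\eps^{-q}$ with $C',q$ independent of $\nu$ and of the parameters. For fixed $\nu$, the function $e^{iCu}F_\nu(\phi(u))$ is bounded in the upper half plane, because $e\cdot x\leq C$ on the support of $f$. By the maximum principle, $F_\nu(\phi(u))$ converges for $\Im u>0$, and
\[
 |F_\nu(\phi(u))|\leq C'\eps^{-q}e^{C\Im u}.
\]

It remains to see that the discs cover $\CW$. Given $k=p'+ue+z'/u\in\CW$, put $\eps=\eta\Im u/|u|^2$ and solve $\phi(u)=k$ for the real vectors $z''$ and $p''$. As $|u|\to\infty$, we have $G_\pm(u)\to0$ and
\[
 \frac{\Im G_\pm(u)}{\Im(1/u)}=\int\frac{|u|^2}{|u\mp v|^2}\,\sigma(dv)\longrightarrow1,
\]
uniformly in $\arg u$. The imaginary part of the equation gives $z''=z'-z_-+\eta\gamma+o(1)$, and the real part gives $p''=p'+o(1)$. These parameters are allowed if $\eta$ is small and $R$ is large. Since $|\Im k|$ is comparable to $\Im u$, we obtain the required bounds, and the convergence is locally uniform by Vitali's theorem.
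\end{proof}

\begin{corollary}\label{cor:curves}
In the situation of Proposition~\ref{prop:disc}, let
\[
 k(u)=p'+ue+z'/u+O(u^{-2}),\qquad p'\in\Ball_\eta(p),\quad z'\in\Ball_\eta(z),
\]
with a remainder that is holomorphic at $\infty$ and real for real $u$. Let $|u|$ be large. If $\Im u>0$, then $k(u)\in\CW$. If $u$ is real, then $\CW$ contains a local tube at $k(u)$ whose cone contains $dk/du$.
\end{corollary}

\begin{proof}
For large $|u|$ with $\Im u>0$, the set $\CW$ contains every point $ue+V$ with $\Re V$ close to $p'$ and $\Im V/\Im(1/u)$ close to $z'$. The first claim follows because the remainder has imaginary part $O(|u|^{-3}\Im u)$. For the second, let $u_1$ be real and apply the same observation with $u=u_1+it$ to the points $v+it(e-z''/u_1^2)$, where $v$ is near $k(u_1)$, $z''$ is near $z'$, and $t>0$ is small.
\end{proof}

\section{Crossing symmetry for arbitrary particle numbers}\label{sec:main}

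From now on, $e\in\CP$ is the vector with $e_a=-e_b=(1,0,0)$ in the coordinates $(+,-,\perp)$, and $e_j=0$ for $j\in N_0$. We describe the high energy limit by a base point $p$, to which $ue$ will be added.

\begin{definition}\label{def:admissible}
\leavevmode
\begin{enumerate}[a)]
\item A \emph{configuration} is a point $p\in\CP$ with $p_j^2=m_j^2$ for $j\in N_0$,
\[
 p_a^+=p_a^-=p_b^-=0,\qquad p_a+p_b\neq0,
\]
and $p_J^-\neq0$ for all non-empty proper subsets $J\subset N_0$.
\item A channel $I$ is \emph{open} at $p$ if it is of one of the following types:
\begin{enumerate}[(i)]
\item $I\subset N_0$, $|I|\geq2$ and $p_I\in\Sigma$;
\item $I^c\subset N_0$, $|I^c|\geq2$ and $p_I\in\Sigma$;
\item $a\in I$, $b\notin I$ and $p_I^->0$.
\end{enumerate}
A point $x\in\CX\setminus\{0\}$ is \emph{causal} if all its past sets are open. We write $\Gamma_p$ for the open convex cone of all $\delta\in\CP$ with $\delta\cdot x<0$ for every causal~$x$.
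\item The configuration $p$ is \emph{admissible} if $\Gamma_p$ meets the kernel of
\[
 L:\CP\to\Rl^N,\qquad L\delta=(\delta_a^-,\,-\delta_b^-,\,2p_1\cdot\delta_1,\dots,2p_n\cdot\delta_n).
\]
\end{enumerate}
\end{definition}

The map $L$ is surjective: one can first choose the minus components of $\delta$, and then the $\delta_j^+$. Its kernel is the limit of the tangent spaces of $\CM$ as $u\to\infty$. Channels of type (iii) always exist, and placing the points of one of them at a common point in the past of a common position of all others gives a causal $x$. So $0\notin\Gamma_p$.

\begin{example}
Let $n=2$, with particle $1$ incoming and particle $2$ outgoing, as in \cite{BEG65}. The only open channel is $\{a,1\}$, so causal points satisfy $x_a=x_1\leq x_b=x_2$. Any $\delta\in\ker L$ with $\delta_1^->0$ lies in $\Gamma_p$ after adding a large multiple of $e$. Hence every configuration is admissible.
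\end{example}

\begin{theorem}\label{thm:main}
Let $p$ be an admissible configuration. Then there are $R>0$, a holomorphic curve
\[
 k(u)=p+ue+O(1/u)\in\CM_\Cl,\qquad|u|>R,
\]
which is real for real $u$, and a holomorphic function $F$ on a connected open set $\CW\subset\CP_\Cl$, with the following properties.
\begin{enumerate}[a)]
\item $k(u)\in\CW$ for $|u|>R$, $\Im u>0$.
\item Near $k(u)$ with $u>R$, the boundary value of $F|_{\CM_\Cl}$ is the scattering amplitude $\langle B_b^\out(h_b)^*\Psi,B_a^\inn(h_a)\Phi\rangle$.
\item Near $k(u)$ with $u<-R$, the boundary value of $F|_{\CM_\Cl}$ is the crossed amplitude $-\langle B_a^\inn(h_a)^*\Psi,B_b^\out(h_b)\Phi\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\xi$ as in \eqref{eq:R}, with $\xi_j$ close to $p_j^0$ for $j\in N_0$ and with $\xi_a$ large. Then $\xi_I>0$ if $a\in I$, $b\notin I$, and also if $p_I\in\Sigma$ and one of $I,I^c$ lies in $N_0$. In particular, $\xi_I>0$ for all open channels, and $e\in\Gamma_\xi$. By Lemma~\ref{lemma:support}, the function $f=r_\xi$ has the support properties required in Proposition~\ref{prop:disc}.

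For causal $x$, all channels $I(t)$ in \eqref{eq:layer} are open, so $\delta\cdot x\leq0$ for $\delta\in\Gamma_\xi$. The interior point $\gamma$ of $\Gamma_\xi$ therefore lies in $\Gamma_p$.

Put $\mu=(m_a^2+p_{a\perp}^2,\,m_b^2+p_{b\perp}^2,\,0,\dots,0)$. Subtracting a large multiple of a vector in $\Gamma_p\cap\ker L$ from any solution of $Lz=\mu$, we find $z$ with
\[
 Lz=\mu,\qquad-z\in\Gamma_p .
\]
We take $z_+=z$ and $z_-=0$, and an open convex cone $\Gamma_+$ that contains $\gamma$ and $-z$ and satisfies $\overline{\Gamma_+}\setminus\{0\}\subset\Gamma_p$.

To verify \eqref{eq:tubes}, let $k$ lie in the ball of radius $\kappa_0/u$ about $p+ue+gz/u$, where $0\leq g\leq1$. For $i=a,b$, we have
\begin{equation}\label{eq:masses}
 k_i^2=g(m_i^2+p_{i\perp}^2)-p_{i\perp}^2+O(\kappa_0)+O(1/u)<M^2
\end{equation}
if $\kappa_0$ is small and $u$ is large. Also $k_j^2<M^2$ for $j\in N_0$.

Now let $I$ be a channel that is not open, with $|I|,|I^c|\geq2$. We claim that $k_I\notin\Sigma$. If $I$ or $I^c$ lies in $N_0$, this holds because $\Sigma$ is closed. If $a\in I$ and $b\notin I$, then $k_I^-<0$. If $b\in I$ and $a\notin I$, then $k_I^+<0$.

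By \eqref{eq:spectral}, a partition with a cut that is not open therefore does not contribute on our ball, once $K$ has been applied. So for each channel $I$ that is not open, $\tilde f$ agrees there with the Fourier transform of
\[
 f_I=K\langle\Om,(\sT_N-\sT_{I^c}\sT_I)\Om\rangle .
\]
This function vanishes on $U_I^\ell$ by \eqref{eq:factor}. Lemma~\ref{lemma:local} with $s=\kappa_0/u$ gives \eqref{eq:tubes}. Hence $f$ is summable on a set $\CW$ as in Proposition~\ref{prop:disc}, and we let $F$ be the limit function.

Next we construct the curve. For $k=p+ue+y/u$, the functions
\[
 k_a^2-m_a^2,\qquad k_b^2-m_b^2,\qquad u(k_j^2-m_j^2)\quad(j\in N_0)
\]
are polynomials in $y$ and $1/u$, and at $1/u=0$ they are the components of $Ly-\mu$. As $L$ is surjective, the implicit function theorem gives a real analytic common zero $y(1/u)$ with $y(0)=z$. It also shows that the $d(k_i^2)$ are independent along the resulting curve $k(u)$.

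After increasing $R$, Corollary~\ref{cor:curves} gives a). For real $u$, it shows that $\tilde r_\xi$ is the boundary value of $F$ from a local tube at $k(u)$ whose cone contains the tangent vector $dk/du$ of $\CM$. Thus the wave front set of $\tilde r_\xi$ contains no conormal of $\CM$ there, and $F|_{\CM_\Cl}$ has boundary value $\tilde r_\xi|_\CM$. By Proposition~\ref{prop:reduction}, this equals $-c\,\CT$ for both signs of $u$. Dividing $F$ by $-c$ and using \eqref{eq:twosides} proves b) and c).
\end{proof}

We now show that the theorem applies to every process. The configurations we use have widely separated rapidities. This makes transverse displacements of causal points small, and leaves room to satisfy the mass shell conditions with the transverse components of $\delta$.

\begin{proposition}\label{prop:admissible}
For arbitrary masses $m_i$ and arbitrary positive numbers of incoming and outgoing spectators, the admissible configurations form a non-empty open subset of the set of all configurations.
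\end{proposition}

\begin{proof}
Under a small change of $p$, the set of open channels can only shrink, so $\Gamma_p$ can only grow. Since $\ker L$ depends continuously on $p$, admissibility is an open condition.

To find an admissible $p$, label the spectators so that $1,\dots,r-1$ and $n$ are outgoing, and $r,\dots,n-1$ are incoming. Fix non-zero vectors $p_{j\perp}$ with non-zero sum, and any $p_{a\perp}$. For large $\rho$, put
\[
 p_j^-=-\rho^j\ \ (j<r),\qquad p_j^-=\rho^j\ \ (r\leq j<n),\qquad p_n^-=-\sum_{j<n}p_j^- .
\]
The mass shell conditions determine $p_j^+=(m_j^2+p_{j\perp}^2)/p_j^-$. Define $\delta\in\ker L$ by
\[
 \delta_j=\Big(p_j^+,\ p_j^-,\ \frac{m_j^2+p_{j\perp}^2}{p_{j\perp}^2}\,p_{j\perp}\Big),\qquad
 \delta_a=(\lambda,0,0),\qquad\delta_b=-\delta_a-\delta_{N_0},
\]
where $\lambda$ is large, depending on $\rho$. We show that $\delta\in\Gamma_p$. Below, $c,C$ and the constants implicit in $\asymp$ are independent of $\rho$.

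\emph{The open channels.} For a set $I$ containing some but not all spectators, let $\beta(I)$ be the largest spectator index that $I$ separates from $n$. Then $|p_I^-|\asymp\rho^{\beta(I)}$. The sign of $p_I^-$ is that of $p_{\beta(I)}^-$ if $n\notin I$, and the opposite one if $n\in I$. Every open channel has $\delta_I^-=p_I^->0$. So for open $I$,
\begin{equation}\label{eq:beta}
 \begin{aligned}
 \beta(I)&=\max(N_0\cap I)\geq r&&\text{if }n\notin I,\\
 \beta(I)&=\max(N_0\setminus I)<r&&\text{if }n\in I .
 \end{aligned}
\end{equation}

Let $J\subset N_0$ with $|J|\geq2$ and $\pm p_J\in\Sigma$. Then $p_J^+p_J^-\geq c$, while $|p_J^+|\leq C\rho^{-\min J}$. Hence $\beta(J)\geq\min J$, and equality is impossible by the definition of $\beta$. In particular $\min J\leq n-2$, so that $p_J^+=p^+_{\min J}(1+O(1/\rho))$.

For $I$ of type (i), this gives $\beta(I)>\min I\geq r$. By \eqref{eq:beta} we have $n\notin I$, so $I$ consists of incoming spectators, and $\delta_I^+\asymp\rho^{-\min I}$. For $I$ of type (ii), it gives $\min I^c<r$ and $\delta_I^+\asymp\rho^{-\min I^c}$. For $I$ of type (iii), we have $\delta_I^+\geq\lambda/2$.

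\emph{A spanning tree.} Let $x$ be causal. For each $l$, the set $\{i:x_i\leq x_l\}$ is an open channel or all of $N$. By \eqref{eq:beta}, an open channel containing $n$ contains all incoming spectators. An open channel containing $b$ or an outgoing spectator is not of type (i), and so contains $a$. Therefore
\begin{equation}\label{eq:tree}
 x_j\leq x_n\quad(r\leq j<n),\qquad x_a\leq x_l\quad(l\in\{b,1,\dots,r-1,n\}).
\end{equation}
These pairs are the edges of a tree with vertex set $N$.

Let $x_i\leq x_l$ be one of the relations \eqref{eq:tree}, and let $I,J$ be past sets of $x$ that contain $i$ but not $l$. We claim that
\begin{equation}\label{eq:product}
 \delta_J^+\,\delta_I^-\geq c\rho .
\end{equation}
Note that $I\cap J$ and $I\cup J$ are past sets as well, and hence open.
\begin{itemize}
\item If $J$ is of type (iii), the claim follows from the choice of $\lambda$.
\item If $J$ is of type (i), then $i\neq a$, so $l=n$. The channel $I\cap J$ is of type (i) and has at least two elements. Thus $\min J<\max(I\cap J)\leq\beta(I)$.
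\item If $J$ is of type (ii) and $n\notin I$, then $\min J^c<r\leq\beta(I)$.
\item If $J$ is of type (ii) and $n\in I$, we use that $I\cup J$ is of type (ii), so that $I^c\cap J^c$ has at least two elements. Thus $\min J^c<\max(I^c\cap J^c)\leq\beta(I)$.
\end{itemize}
Since $\delta_I^-\asymp\rho^{\beta(I)}$, this proves \eqref{eq:product}.

\emph{The sign of $\delta\cdot x$.} Put $J(s)=\{i:x_i^-<s\}$ and $I(t)=\{i:x_i^+<t\}$. As in \eqref{eq:layer},
\[
 \delta\cdot x=-\frac A2-\sum_i\delta_{i\perp}\cdot x_{i\perp},\qquad
 A=\int\delta^+_{J(s)}\,ds+\int\delta^-_{I(t)}\,dt .
\]
Whenever $J(s)$ or $I(t)$ is a channel, it is a past set, and the corresponding integrand is positive. For an edge $x_i\leq x_l$ of the tree, restrict the integrals to $x_i^-<s<x_l^-$ and $x_i^+<t<x_l^+$. With $y=x_l-x_i\in\overline{V_+}$, \eqref{eq:product} gives
\[
 A\geq2\,(c\rho\,y^+y^-)^{1/2}\geq2\,(c\rho)^{1/2}|y_\perp| .
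\]
So all transverse distances are at most $C\rho^{-1/2}A$. If $A$ were zero, all points would coincide, and hence $A>0$. The $\delta_{i\perp}$ have sum zero and do not depend on $\rho$. We conclude that $\delta\cdot x\leq-(\frac12-C\rho^{-1/2})A<0$ for large $\rho$.
\end{proof}

\section{Crossing symmetry of production amplitudes}\label{sec:production}

With only one incoming spectator, the outgoing spectators can be left untouched. We now take $N=\{a,b,c\}$ and replace them by an arbitrary vector $\Psi$. Let $E$ be the spectral measure of $P$. We use $(k_a,k_b)$ as coordinates on $\CP$. For a total momentum $Q$ of $\Psi$, the momentum of $c$ is $Q-k_a-k_b$, and the complex mass shell is
\[
 \CM_Q=\{k\in\CP_\Cl:\ k_a^2=m_a^2,\ k_b^2=m_b^2,\ (Q-k_a-k_b)^2=m_c^2\}.
\]

Fix $Q_0\in\Sigma$, a momentum $p_c\in H_{m_c}$ with $p_c^-=Q_0^-$ and $p_c\neq Q_0$, and any $p_a=(0,0,p_{a\perp})$. Every negative value of the squared momentum transfer $(Q_0-p_c)^2$ occurs in this way. For $Q$ near $Q_0$, adjust $p_c$ so that $p_c^-=Q^-$, keeping $p_{c\perp}$ fixed, and put $p(Q)=(p_a,\,Q-p_c-p_a)$. The implicit function argument in the proof of Theorem~\ref{thm:main}, with $y_a^+=0$ and $y_{a\perp}=0$, gives curves
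\[
 k(u,Q)=p(Q)+ue+z(Q)/u+O(u^{-2})\in\CM_Q .
\]
They depend analytically on $Q$, are real for real $u$, and satisfy
\begin{equation}\label{eq:ka}
 k_a(u,Q)=\big(u,\ (m_a^2+p_{a\perp}^2)/u,\ p_{a\perp}\big).
\end{equation}

\begin{theorem}\label{thm:production}
There are a neighbourhood $\Delta$ of $Q_0$, a number $R$, a connected open set $\CW\subset\CP_\Cl$ and a holomorphic function $F:\CW\to E(\Delta)\Hil$ with the following properties, for all $Q\in\Delta$ and $\Psi\in E(\Delta)\Hil$.
\begin{enumerate}[a)]
\item $k(u,Q)\in\CW$ for $|u|>R$, $\Im u>0$.
\item Near $k(u,Q)$ with $u$ real, the restriction of $\langle\Psi,E(dQ)F(k)\rangle$ to $k\in\CM_Q$ has the boundary value
\[
 \begin{cases}
 \phantom{-}\langle B_b^\out(h_b)^*\Psi,\,B_a^\inn(h_a)B_c^\inn(h_c)\Om\rangle,&u>R,\\[1mm]
 -\langle B_a^\inn(h_a)^*\Psi,\,B_b^\out(h_b)B_c^\out(h_c)\Om\rangle,&u<-R .
 \end{cases}
\]
\end{enumerate}
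\end{theorem}

\begin{proof}
For small $\Delta$ and $\Psi\in E(\Delta)\Hil$, consider the bounded functions
\[
 f_\xi=\langle\Psi,(KR_\xi)\Om\rangle\big|_{x_c=0}
\]
on $\CX$. Let $f=f_\xi$ with $(\xi_a,\xi_b,\xi_c)=(1,-2,1)$. Then $e\in\Gamma_\xi$, and the vector $\gamma$ of Lemma~\ref{lemma:support} has $\gamma_a\in V_+$ and $-\gamma_b\in V_+$.

Write $p=p(Q_0)$ and $z=z(Q_0)$, and consider the balls of radius $\kappa_0/|u|$ about $p+ue+gz/u$ for large $|u|$. Of the conditions \eqref{eq:spectral}, those coming from the vacuum on the right remain valid, with $k_c=Q-k_a-k_b$ and $Q\in\overline\Delta$. Cuts with one element do not contribute, by \eqref{eq:masses} and because $k_c$ is close to $p_c$. The cut $\{a,b\}$ does not contribute, because $Q_0-p_c\notin\Sigma$. The signs of the plus components then leave only the cut $\{a,c\}$ for $u>0$, and only the cut $\{b,c\}$ for $u<0$.

For $u>0$, it follows that $\tilde f=\tilde f_{\xi'}$ on these balls whenever $\xi_b'<0$. For each channel $I\neq\{a,c\}$, there is such a $\xi'$ with $\xi'_I<0$, and then $f_{\xi'}$ vanishes on $U_I^\ell$. The points outside all these $U_I$ satisfy $x_a=x_c\leq x_b$. So Lemma~\ref{lemma:local} applies to every open convex cone $\Gamma_+$ whose closure, apart from $0$, lies in $\{-\delta_b\in V_+\}$.

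For $u<0$, we have $\tilde f=\tilde f_{\xi'}$ whenever $\xi'_a>0$. This covers all channels $I\neq\{a\}$, and leaves the points $x_a\leq x_b=x_c$. So the lemma applies in the same way to cones $\Gamma_-$ in $\{\delta_a\in V_+\}$.

We can write $z=z_++z_-$ with $(z_+)_b\in V_+$ and $-(z_-)_a\in V_+$. Choosing $\Gamma_\pm$ to contain $\gamma$ and $-z_\pm$, we obtain from Proposition~\ref{prop:disc} that $f$ is summable on a set $\CW$ independent of $\Psi$. By the uniform boundedness principle, the limit has the form $\langle\Psi,F(k)\rangle$, where $F$ is holomorphic and $\|F(k)\|\leq C|\Im k|^{-q}$ on bounded sets. After shrinking $\Delta$, Corollary~\ref{cor:curves} applies uniformly to all curves $k(\cdot,Q)$. This gives a).

By translation covariance, the Fourier transform of $\langle\Psi,(KR_\xi)\Om\rangle$ in all three points is a constant times the boundary value of $\langle\Psi,E(dQ)F(k)\rangle$. The $k$-components of its wave front vectors thus lie in the dual of an open cone containing $\partial k/\partial u$. A non-zero conormal of the mass shell has a non-zero $k$-component annihilating $\partial k/\partial u$, so it is not in the wave front set.

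The proof of Proposition~\ref{prop:reduction} now applies with $\Psi$ in place of the left vacuum. The only change is the reason why the term $B_c^\out R'_{\{a,b\}}\Om$ vanishes: the smeared operator $R'_{\{a,b\}}$ transfers a momentum near $Q_0-p_c\notin\Sigma$. Since $B_c^\inn(h_c)\Om=B_c^\out(h_c)\Om$, we obtain b) after normalizing $F$.
\end{proof}

The crossed amplitude in this theorem has the roles of incoming and outgoing states reversed. A second crossing reverses them again. The two steps are joined by analyticity in the direction of the colliding particles, which goes back to Lehmann \cite{Lehmann} and, for production amplitudes, to Ascoli and Minguzzi \cite{AM}.

\begin{corollary}\label{cor:channels}
Let $Q_0^2\geq M^2$, and let $\Psi$ have spectral support near $Q_0$. Then the production amplitudes
\[
 \langle B_b^\out(h_b)^*\Psi,\,B_a^\inn(h_a)B_c^\inn(h_c)\Om\rangle,
 \qquad
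 \langle B_c^\out(h_c)^*\Psi,\,B_a^\inn(h_a)B_b^\inn(h_b)\Om\rangle,
\]
each taken in its high energy region from Theorem~\ref{thm:production}, are analytic continuations of each other on the complex mass shell. The state $\Psi$ and its momentum are fixed along the path.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:production} twice with the same $p_a$, the second time with $b$ and $c$ exchanged. At a large negative value of $u$, both continuations end in the distribution
\[
 -\langle\Psi',B_b^\out(h_b)B_c^\out(h_c)\Om\rangle,\qquad\Psi'=B_a^\inn(h_a)^*\Psi .
\]
By \eqref{eq:ka}, the two end points have the same $k_a$ and $Q$. They therefore lie on one sphere of pairs $(k_b,k_c)\in H_{m_b}\times H_{m_c}$ with fixed sum, and this sphere is connected because $d\geq3$. It suffices to show that the distribution is real analytic along it.

Consider $K_bK_c\langle\Psi',R\,\Om\rangle$ for the two products $R=\sT_{\{b,c\}}-B_bB_c$ and $R=\sT_{\{b,c\}}-B_cB_b$. As distributions in $k_b+k_c$, their Fourier transforms are holomorphic in $k_b$ in the forward and the backward tube, respectively. They agree for $k_b^2,k_c^2<M^2$. By the edge of the wedge theorem, they are holomorphic in $k_b$ near the sphere.

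By the last step in the proof of Proposition~\ref{prop:reduction}, their restriction to the mass shell is a non-zero multiple of $\langle\Psi',(B_b^\out B_c^\out-B_b^\inn B_c^\inn)\Om\rangle$. The second term vanishes, because $Q^2>m_b^2,m_c^2$ forces $-k_a$ to differ from $k_b$ and $k_c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Araki61} H.~Araki, \emph{Generalized retarded functions and analytic function in momentum space in quantum field theory}, J. Math. Phys. \textbf{2} (1961), 163--177.

\bibitem{Araki99} H.~Araki, \emph{Mathematical Theory of Quantum Fields}, Oxford University Press, 1999.

\bibitem{AM} R.~Ascoli and A.~Minguzzi, \emph{Analytic properties of production amplitudes}, Phys. Rev. \textbf{118} (1960), 1435--1438.

\bibitem{BT} M.~S.~Baouendi and F.~Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. \textbf{113} (1981), 387--421.

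\bibitem{BBS} H.-J.~Borchers, D.~Buchholz and B.~Schroer, \emph{Polarization-free generators and the S-matrix}, Commun. Math. Phys. \textbf{219} (2001), 125--140.

\bibitem{Bros} J.~Bros, \emph{Derivation of asymptotic crossing domains for multiparticle processes in axiomatic quantum field theory: a general approach and a complete proof for $2\to3$ particle processes}, Phys. Rep. \textbf{134} (1986), 325--390.

\bibitem{BEG65} J.~Bros, H.~Epstein and V.~Glaser, \emph{A proof of the crossing property for two-particle amplitudes in general quantum field theory}, Commun. Math. Phys. \textbf{1} (1965), 240--264.

\bibitem{BEG72} J.~Bros, H.~Epstein and V.~Glaser, \emph{Local analyticity properties of the $n$ particle scattering amplitude}, Helv. Phys. Acta \textbf{45} (1972), 149--181.

\bibitem{Buchholz} D.~Buchholz, \emph{Harmonic analysis of local operators}, Commun. Math. Phys. \textbf{129} (1990), 631--641.

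\bibitem{CGHM} S.~Caron-Huot, M.~Giroux, H.~S.~Hannesdottir and S.~Mizera, \emph{Crossing beyond scattering amplitudes}, JHEP \textbf{04} (2024), 060.

\bibitem{CGL} R.~Correa da Silva, L.~Giorgetti and G.~Lechner, \emph{Crossing symmetry and the crossing map}, arXiv:2402.15763.

\bibitem{CL} R.~Correa da Silva and G.~Lechner, \emph{Modular structure and inclusions of twisted Araki--Woods algebras}, Commun. Math. Phys. \textbf{402} (2023), 2339--2386.

\bibitem{EGM} H.~Epstein, V.~Glaser and A.~Martin, \emph{Polynomial behaviour of scattering amplitudes at fixed momentum transfer in theories with local observables}, Commun. Math. Phys. \textbf{13} (1969), 257--316.

\bibitem{EGS} H.~Epstein, V.~Glaser and R.~Stora, \emph{General properties of the $n$-point functions in local quantum field theory}, in: Structural Analysis of Collision Amplitudes (Les Houches 1975), North-Holland, 1976.

\bibitem{Hormander} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

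\bibitem{Lehmann} H.~Lehmann, \emph{Analytic properties of scattering amplitudes as functions of momentum transfer}, Nuovo Cimento \textbf{10} (1958), 579--589.

\bibitem{Mizera} S.~Mizera, \emph{Crossing symmetry in the planar limit}, Phys. Rev. D \textbf{104} (2021), 045003.

\bibitem{Schroer} B.~Schroer, \emph{Uniqueness of inverse scattering problem in local quantum physics}, arXiv:hep-th/0106066.

\end{thebibliography}

\end{document}
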